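\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\hgt}[1]{\llbracket #1\rrbracket}
\newcommand{\tp}[1]{{}^t\!#1}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Spin}{Spin}
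\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}

\title{Poisson summation for rational curves on quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Schwartz spaces and unitary Fourier transforms for the spaces of rational curves of any degree $d\geq 2$ on quadrics of even dimension greater than $2d$, and prove a Poisson summation formula for them. A graded variant proves the Poisson summation conjecture for a new family of affine spherical varieties.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a number field and $Y$ be an affine spherical variety over $F$. The Poisson summation conjecture of Braverman--Kazhdan, Ng\^o and Sakellaridis \cite{BK00,Ngo,Sak} predicts that $Y$ has a Schwartz space and a Fourier transform, and that the transform preserves the sum over rational points for test functions satisfying local conditions which remove boundary terms. (See \cite[\S1]{GHL} for this formulation.) In this article we establish such a theory for a new family of spherical varieties, and for an infinite series of moduli spaces of curves, most of which are far from spherical.

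Let $V$ be a non-degenerate quadratic space over $F$, with bilinear form $(\,,\,)$, and let $d\geq 2$. For $y=(y_0,\dots,y_d)\in V^{d+1}$, put
\[
   y(t)=y_0+y_1t+\dots+y_dt^d,\qquad T(y)=\big((y_i,y_j)\big)_{0\leq i,j\leq d}.
\]
We consider a subspace $\bV\subset V^{d+1}$ and a cone $Y\subset\bV$, defined by $r$ quadratic equations, in three cases. All the quadratic spaces below are assumed to have even dimension.
\begin{enumerate}[label=(\Alph*),leftmargin=2.5em]
\item $\dim V>2d+2$, $\bV=V^{d+1}$, $r=2d+1$, and
\[
   Y=\{y\in\bV:\ (y(t),y(t))=0\text{ identically in }t\}.
\]
This is the cone over the space of degree $d$ quasimaps from $\mathbb{P}^1$ to the quadric in $\mathbb{P}(V)$.
\item $d$ is even, $V=V_0\perp V_1$ with $\dim V_0>d+2$ and $\dim V_1>d$, $\bV=\{y:y_i\in V_{i\bmod 2}\}$, $r=d+1$, and $Y$ is given by the same identity as in (A).
\item $d=2$, $V=V_0\perp V_1\perp V_2$ with all $\dim V_i>2$, $\bV=\{y:y_i\in V_i\}$, $r=2$, and $Y$ is given by $(y_0,y_0)=(y_1,y_1)=(y_2,y_2)$.
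\end{enumerate}
Let $Y^\circ\subset Y$ be the smooth open subvariety where $\det T(y)\neq 0$. In case (A) it parametrizes the rational normal curves whose linear span is non-degenerate.

Let $\Gamma$ be the group $\mathrm{O}(V)\times\SL(2)$ in case (A), the group $\mathrm{O}(V_0)\times\mathrm{O}(V_1)\times\GL(1)$ in case (B), and the group $\prod_i\mathrm{O}(V_i)$ in case (C). It acts on $Y$, with $\SL(2)$ and its diagonal torus $\GL(1)$ acting by changing the parameter $t$. Scalars act on functions on $Y^\circ$ by
\[
   \sigma(\lambda)u(y)=|\lambda|^{\frac{\dim\bV}{2}-r}\,u(\lambda y).
\]

\begin{thm}\label{thm:intro}
In each of the cases {\rm (A), (B), (C)}, there exist
\begin{enumerate}
\item[--] for every place $v$, a space $\cS(Y(F_v))$ of smooth functions on $Y^\circ(F_v)$, stable under $\Gamma(F_v)\times F_v^\times$, together with a linear automorphism $\cF_Y$ of it,
\item[--] for almost all $v$, a function $b_{Y,v}\in\cS(Y(F_v))$ which is supported on $Y(\cO_v)$, equals $1$ on $Y^\circ(\cO_v)$, and is fixed by $\cF_Y$,
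\end{enumerate}
such that the following holds.
\begin{enumerate}[leftmargin=2em,label=(\roman*)]
\item $\cS(Y(F_v))$ contains the restrictions of all Schwartz functions on $\bV(F_v)$, and is a dense subspace of $L^2(Y^\circ(F_v))$ for the Leray measure. The operator $\cF_Y$ is unitary, commutes with $\Gamma(F_v)$, and satisfies $\cF_Y\,\sigma(\lambda)=\sigma(\lambda^{-1})\,\cF_Y$.

\item Let $u=\bigotimes_v u_v$ with $u_v\in\cS(Y(F_v))$ for all $v$ and $u_v=b_{Y,v}$ for almost all $v$. Suppose that there are two distinct finite places $v_1,v_2$ with
\[
   u_{v_1}\in C_c^\infty(Y^\circ(F_{v_1})),\qquad \cF_Yu_{v_2}\in C_c^\infty(Y^\circ(F_{v_2})).
\]
Then
\[
   \sum_{y\in Y^\circ(F)}u(y)=\sum_{y\in Y^\circ(F)}\cF_Yu(y),
\]
and both sums converge absolutely.

\item For $u$ as in {\rm(ii)} and every quasi-character $\chi$ of $F^\times\backslash\bA^\times$, the integral
\[
   \zeta(u,\chi)=\int_{F^\times\backslash\bA^\times}\Big(\sum_{y\in Y^\circ(F)}\sigma(\lambda)u(y)\Big)\chi(\lambda)\,d^\times\lambda
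\]
converges absolutely, and $\zeta(u,\chi)=\zeta(\cF_Yu,\chi^{-1})$.
\end{enumerate}
\end{thm}

\begin{rmk}
In case (B) with $d=2$, we have
\[
   Y=\big\{(y_0,y_1,y_2)\in V_0\times V_1\times V_0:\ (y_0,y_0)=(y_2,y_2)=2(y_0,y_2)+(y_1,y_1)=0\big\}.
\]
This variety is spherical (Proposition~\ref{prop:spherical}), so the theorem proves the Poisson summation conjecture for it. In case (A), the matrices $T(y)$ fill a vector space of dimension $d(d-1)/2$ over $\bar F$. Hence the orbits of $\Gamma\times\GL(1)$ have codimension at least $d(d-1)/2-4$, and there is no open orbit once $d\geq 4$. The conjecture for general spherical varieties remains open. We do not determine the boundary terms which appear when the conditions at $v_1,v_2$ are dropped.
\end{rmk}

\begin{rmk}
Summation formulas are known for Braverman--Kazhdan spaces \cite{BK02,GHL,Hsu}, in particular for quadric cones \cite{Getz,Hsu26}, and for certain schemes related to Schubert varieties \cite{CG}. Twisted versions are proved in \cite{Gu,GGH}. For split $V$, the spaces of curves of degree $0$ and $1$ are closures of Braverman--Kazhdan spaces. To our knowledge, no instance of (A) or (B) has been treated before.

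The closest earlier work concerns case (C), which is due to Getz and B.~Liu \cite{GL}. The idea of integrating a Braverman--Kazhdan summation formula against a theta function is theirs. Getz and Hsu \cite{GH} showed that the resulting transform is intrinsic to $Y$, and Getz, Hsu and Leslie \cite{GHL} proved its unitarity at finite places by means of an explicit formula. We include case (C) because our argument also gives unitarity at the archimedean places.
\end{rmk}

The proof has three ingredients.
\begin{itemize}[leftmargin=2em]
\item For every $n$, the group $\Sp(2n)$ has an open orbit on a cone of pure spinors for $\Spin(4n)$, whose stabilizer is the additive group of $n\times n$ Hankel matrices. These are dual to the equations of $Y$ in case (A), with $n=d+1$. For $d=2$, our three orbits are split forms of orbits which underlie known Rankin--Selberg integrals. These are Pollack's spin integral on $\GSp(6)$ \cite{Pol} in case (A), Furusawa's integral on $\GSp(4)\times\GL(2)$ \cite{Fur}, written as a pullback from $\mathrm{GU}(3,3)$ as in \cite[\S2.1]{Liu}, in case (B), and the triple product integral \cite{Gar,PSR} in case (C).
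\item The $L^2$-norm on $Y$ is an integral of matrix coefficients, as in Li's construction of unitary theta lifts \cite{Li}. This shows at once, and at every place, that $\cF_Y$ is well defined and unitary.
\item We unfold only against compactly supported functions, and then extend the unfolded integrals to functions of moderate growth. A similar extension of zeta integrals is used in \cite{BPCZ}. It spares us any analysis of the non-open orbits, and any cuspidality assumption on the theta function.
\end{itemize}

\vspace{1em}
\noindent{\bf Notation.} We write $\bA$ for the ad\`eles of $F$ and fix a nontrivial character $\psi=\bigotimes_v\psi_v$ of $F\backslash\bA$. For an algebraic group $J$, put $[J]=J(F)\backslash J(\bA)$. Groups act on the right on row vectors, and $R$ denotes right translation of functions. Local Haar measures give volume $1$ to the integral points at almost all places. For unipotent $J$ they are chosen so that $[J]$ has volume $1$.

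Every $F$-vector space is given a basis, and $\|z\|_v$ is the largest absolute value of a coordinate of $z$. For an adelic vector $z=(z_\infty,z_f)$, put $\|z_\infty\|=\max_{v\mid\infty}\|z\|_v$. For an invertible matrix $a$, put
\[
   \hgt{a}_v=\max\{1,\|a\|_v,\|a^{-1}\|_v\},\qquad \hgt{a}=\prod_v\hgt{a}_v.
\]
We drop the subscript $v$ when a place is fixed. In estimates, $A\geq 0$ is arbitrary. The exponent $c$ may change from line to line, but it never depends on $A$.

\section{Pure spinors and the open orbit}

\subsection{The setup}
Put $n=d+1$. Partition $\{0,\dots,d\}$ into blocks $J_\alpha$, so that $\bV$ consists of the $y$ with $y_i\in V_\alpha$ for $i\in J_\alpha$. There is one block in case (A), where $V_\alpha=V$, and there are two in case (B) and three in case (C). With $n_\alpha=|J_\alpha|$, our assumptions on dimensions say that
\begin{equation}\label{eq:dim}
   \tfrac12\dim V_\alpha\geq n_\alpha+1 .
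\end{equation}

Let $W$ be a symplectic space with symplectic basis $e_0,\dots,e_d,e_0^*,\dots,e_d^*$, where $\langle e_i,e_j^*\rangle=\delta_{ij}$. Let $W_\alpha$ be the span of the $e_i,e_i^*$ with $i\in J_\alpha$, and put $H=\prod_\alpha\Sp(W_\alpha)$. Let $M=\prod_\alpha\GL(n_\alpha)\subset\GL(n)$, and let $\Sym$ be the space of symmetric $n\times n$ matrices which are block diagonal for our partition. For $a\in M$ and $B\in\Sym$, put
\[
   \m(a)=\begin{bmatrix}a&\\&\tp{a}^{-1}\end{bmatrix},\qquad \n(B)=\begin{bmatrix}1&B\\&1\end{bmatrix}.
\]

In cases (A) and (B), let $\cH\subset\Sym$ consist of the Hankel matrices, {\it i.e.} those for which $B_{ij}$ depends only on $i+j$. In case (C), let it consist of the matrices of trace zero. Put
\[
   N=\n(\Sym),\qquad N_0=\n(\cH).
\]
Let $\cH^\perp\subset\Sym$ be the orthogonal complement of $\cH$ for the pairing $\Tr(BT)$. Then
\[
   \dim\cH=r,\qquad Y=\{y\in\bV:T(y)\in\cH^\perp\}.
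\]
The space $\cH^\perp$ contains an invertible matrix. In case (C) take the identity. Otherwise take a symmetric antidiagonal matrix whose antidiagonal entries are nonzero and have sum zero, which is possible because $d\geq2$. The map $T:\bV\to\Sym$ satisfies $T(ya)=\tp{a}\,T(y)\,a$. So it is a submersion wherever $\det T(y)\neq0$, and $Y^\circ$ is smooth.

Since the $V_\alpha$ have even dimension, $H$ has a Weil representation $\omega$ on the Schwartz space $\cS(\bV)$, both locally and adelically. It is unitary, commutes with $\prod_\alpha\mathrm{O}(V_\alpha)$, and satisfies
\begin{equation}\label{eq:weil}
\begin{aligned}
   \omega(\n(B))\phi(y)&=\psi_{T(y)}(B)\,\phi(y),\qquad\text{where }\psi_T(B)=\psi\big(\tfrac12\Tr BT\big),\\
   \omega(\m(a))\phi(y)&=\prod_\alpha\chi_{V_\alpha}(\det a_\alpha)\,|\det a_\alpha|^{\frac{\dim V_\alpha}{2}}\cdot\phi(ya).
\end{aligned}
\end{equation}
Here $\chi_{V_\alpha}$ is the quadratic character attached to the discriminant of $V_\alpha$.

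\subsection{The open orbit}
We will use the following group $G$, irreducible representation $U$, and orbit $X\subset U$ of highest weight vectors:
\[
\begin{array}{llll}
   \text{(A)}&G=\Spin(4n),&U\text{ a half-spin representation},&\dim X=n(2n-1)+1,\\[.5ex]
   \text{(B)}&G=\SL(2n),&U=\bigwedge^nF^{2n},&\dim X=n^2+1,\\[.5ex]
   \text{(C)}&G=\Sp(6),&U\text{ the primitive part of }\bigwedge^3F^6,&\dim X=7.
\end{array}
\]
In each case $G$ is split, and $X=P^{\mathrm{der}}\backslash G$ for a maximal parabolic subgroup $P$ which is conjugate to its opposite.

\begin{prop}\label{prop:orbit}
There exist a homomorphism $H\to G$ and a point $x_0\in X(F)$ with the following properties.
\begin{enumerate}[leftmargin=2em,label=(\roman*)]
\item The stabilizer of $x_0$ in $H$ is $N_0$, and the orbit $x_0H$ is open in $X$.
\item $x_0\m(\lambda)=\lambda^{-1}x_0$ for all scalar matrices $\lambda$.
\item There are linear maps $p:U\to M_{n,n}$ and $p':U\to\Sym/\cH$ such that
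\[
   p\big(x_0\n(B)\m(a)\big)=a^{-1},\qquad p'\big(x_0\n(B)\big)=B\bmod\cH .
\]
\end{enumerate}
\end{prop}

\begin{proof}
\underline{Case (A).} Give $\bW=W\oplus W$ the split quadratic form $(w_1,w_2)\mapsto\langle w_1,w_2\rangle$. The diagonal action of $H=\Sp(W)$ preserves it. As $H$ is simply connected, this action lifts to $H\to G=\Spin(\bW)$.

Write $\bW=\bE\oplus\bE^*$, where $\bE$ (resp. $\bE^*$) consists of the pairs of vectors in the span of the $e_i$ (resp. the $e_i^*$). These are maximal isotropic subspaces in duality. Put
\[
   E=\mathrm{span}\{(e_i,e_{i+1}):0\leq i<d\}\subset\bE .
\]
With the convention $e^*_{-1}=e^*_{d+1}=0$, its annihilator in $\bE^*$ is
\[
   E^\perp=\mathrm{span}\{(e^*_j,e^*_{j-1}):0\leq j\leq d+1\}.
\]
The subspace $L=E\oplus E^\perp$ is maximal isotropic. (It is a sum of two singular blocks in Kronecker's normal form for pencils.)

Realize the spin representation on $\bigwedge\bE^*$. The pure spinor attached to $L$ is a generator $x_0$ of $\bigwedge^{n+1}E^\perp$, and we let $U$ be the half-spin representation containing it. In this model, $\m(a)$ acts by $\det a$ times its natural action, which gives (ii). The element $\n(B)$ acts by exterior multiplication by $\exp(\beta_B)$, where $\beta_B\in\bigwedge^2\bE^*$ is linear in $B$. As an alternating form on $\bE$, it satisfies, up to an overall sign,
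\[
   \beta_B\big((e_i,e_{i+1}),(e_j,e_{j+1})\big)=B_{i+1,j}-B_{i,j+1}.
\]
Now $\beta_B\wedge x_0=0$ if and only if $\beta_B$ vanishes on $E\times E$, {\it i.e.} if and only if $B$ is a Hankel matrix. Hence $N_0$ fixes $x_0$. Moreover, the component $\beta_B\wedge x_0$ of degree $n+3$ of $x_0\n(B)$ is an injective linear function of $B\in\Sym/\cH$. A left inverse of it gives $p'$.

The component of degree $n+1$ of $x_0\n(B)\m(a)$ is $x_0\m(a)$. Under the isomorphism $\bigwedge^{n+1}\bE^*\cong\bigwedge^{n-1}\bE\otimes\bigwedge^{2n}\bE^*$, it becomes a fixed nonzero multiple of
\[
   (\det a)^{-1}\bigwedge_{i=0}^{d-1}(e_ia,\,e_{i+1}a).
\]
For $\tau\in F$, apply the linear map $(w_1,w_2)\mapsto w_2-\tau w_1$. We get $(\det a)^{-1}\bigwedge_i(e_{i+1}-\tau e_i)a$. Identify the $(n-1)$-st exterior power of the space of row vectors with the space of column vectors. Then this element is, up to a fixed sign,
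\[
   a^{-1}\cdot\tp{(1,\tau,\dots,\tau^d)}.
\]
Using $n$ distinct values of $\tau$ and inverting a Vandermonde matrix, we obtain $p$.

For a subspace $Z\subset W$, put $Z'=\{w_2:(w_1,w_2)\in L\text{ for some }w_1\in Z\}$. Starting from $Z=0$ and iterating, we get the span of $e_d^*$, then the span of $e^*_{d-1},e^*_d$, and eventually the span of all the $e_i^*$. An element of $H$ fixing $x_0$ preserves $L$, and hence preserves this last subspace. So it has the form $\n(B)\m(a)$. Applying $p$ and then $p'$ shows that $a=1$ and $B\in\cH$. Finally,
\[
   \dim H-\dim N_0=n(2n+1)-(2n-1)=\dim X .
\]

\underline{Case (B).} Keep the above $\bW$, $L$ and $x_0$. The subspaces $\bW_+=W_0\oplus W_1$ and $\bW_-=W_1\oplus W_0$ of $W\oplus W$ are complementary, isotropic and $H$-stable. So $H\to\Spin(\bW)$ factors through $G=\SL(\bW_+)$, and the restriction of the spin representation to $G$ is $\bigwedge\bW_+$.

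Each of the displayed basis vectors of $L$ lies in $\bW_+$ or in $\bW_-$, and $\frac d2+(\frac d2+1)=n$ of them lie in $\bW_+$. Hence $x_0$ generates the line $\bigwedge^n(L\cap\bW_+)$ in $U=\bigwedge^n\bW_+$. The description of the stabilizer, as well as (ii) and (iii), follow from case (A) by restriction. The orbit is open because
\[
   \big(\tfrac d2+1\big)(d+3)+\tfrac d2(d+1)-(d+1)=n^2+1 .
\]

\underline{Case (C).} This case is classical \cite{Gar,PSR}. Take $G=\Sp(W)$ and
\[
   x_0=(e_0+e_1+e_2)\wedge(e^*_0-e^*_1)\wedge(e^*_1-e^*_2).
\]
Then (ii) is clear, and $x_0\n(B)=x_0+(\Tr B)\,e_0^*\wedge e_1^*\wedge e_2^*$. With indices modulo $3$, the coefficient of $e_i\wedge e_i^*\wedge e^*_{i+1}$ in $x_0\n(B)\m(a)$ is $a_{i+1}^{-1}$. This gives (iii). For $i\neq j$, the Lagrangian of $x_0$ meets $W_i\oplus W_j$ in the line through $e_i^*-e_j^*$. So the stabilizer is contained in $N\m(M)$, and we conclude as in case (A).
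\end{proof}

As $N_0$ is a vector group, the points of the open orbit over any field $F'\supset F$ form the single orbit $N_0(F')\backslash H(F')$.

We also need to describe changes of parameter in cases (A) and (B). Identify $e_i$ with $t^i$, so that $E=\{(w_1,w_2)\in\bE:w_2=tw_1\}$. For $g=\left[\begin{smallmatrix}g_1&g_2\\g_3&g_4\end{smallmatrix}\right]\in\SL(2)$, let $a_g$ be the matrix of the substitution
\[
   w(t)\longmapsto(g_3t+g_4)^d\,w\Big(\frac{g_1t+g_2}{g_3t+g_4}\Big).
\]
Then $g$ acts on $Y$ by $y\mapsto ya_g$. Define an action $j$ of $\SL(2)$ on $\bW$ by
\[
   (w_1,w_2)\,j_g=(g_1w_1-g_3w_2,\ g_4w_2-g_2w_1).
\]
It lifts to $\Spin(\bW)$ and commutes with $\Sp(W)$. The subspace $E\,\m(a_g)$ is defined by $(g_3t+g_4)w_2=(g_1t+g_2)w_1$, so $\m(a_g)j_g$ preserves $E$, and hence $L$. Since $\SL(2)$ has no nontrivial characters,
\begin{equation}\label{eq:repar}
   x_0\,\m(a_g)^{-1}=x_0\,j_g .
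\end{equation}
In case (B) we only use diagonal $g$. In both cases $\m(a_g)$ normalizes $N_0$. Its determinant on $\cH$ is $1$, and so is the determinant of each block of $a_g$, because the weights of the diagonal torus on these spaces are symmetric about $0$.

\subsection{Harmonic analysis on $X$}\label{sec:BK}
By (ii) of Proposition~\ref{prop:orbit}, dilation by $\lambda$ multiplies the invariant measure on $X(F_v)$ by $|\lambda|^{2r}$. Put $\sigma_X(\lambda)f(x)=|\lambda|^rf(\lambda x)$.

We use the following known results. The Fourier transform and the summation formula are due to Braverman and Kazhdan \cite{BK02}. The Schwartz space is the one defined in \cite[\S5]{GHL}. For classical groups, Hsu \cite{Hsu} shows that it agrees with the space of \cite{BK02}, and proves the summation formula for it. We identify the spaces attached to $P$ and to its opposite by a fixed rational Weyl element.

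\begin{enumerate}[label=(X\arabic*),leftmargin=3em]
\item There is a space $\cS(X(F_v))$ of smooth functions, stable under $G(F_v)$ and under dilations, with $C_c^\infty(X(F_v))\subset\cS(X(F_v))\subset L^2(X(F_v))$. Its elements satisfy
\[
   |f(x)|\ll_A\|x\|^{-c}(1+\|x\|)^{-A},
\]
and have bounded support if $v$ is finite.
\item There is a unitary automorphism $\cF_X$ of $\cS(X(F_v))$ which commutes with $G(F_v)$ and satisfies $\cF_X\sigma_X(\lambda)=\sigma_X(\lambda^{-1})\cF_X$. It is the integral operator with kernel $\psi(\langle x,x'\rangle_U)$, followed by an operator built from dilations \cite[\S6]{GHL}. Here $\langle\,,\,\rangle_U$ is the invariant bilinear form on $U$.
\item For almost all $v$ there is a basic function $b_{X,v}\in\cS(X(F_v))$ fixed by $\cF_X$. It depends only on $\|x\|$, vanishes for $\|x\|>1$, equals $1$ for $\|x\|=1$, and is bounded by $\|x\|^{-c}$ with $c$ independent of $v$.
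\item Let $f=\bigotimes_vf_v$ lie in the restricted tensor product $\cS(X(\bA))$. If $f_{v_1}$ and $\cF_Xf_{v_2}$ have compact support in $X$ for two finite places $v_1,v_2$, then
\[
   \sum_{x\in X(F)}f(x)=\sum_{x\in X(F)}\cF_Xf(x).
\]
(See \cite[\S6]{BK02} and \cite[\S8]{Hsu}.)
\end{enumerate}

\section{The local Fourier transform}
In this section we fix a place $v$, and write $H,X,Y,\dots$ for the sets of $F_v$-points. Let $K$ be the standard maximal compact subgroup of $H$. We identify $L^2(X)$ with $L^2(N_0\backslash H)$. We integrate over $N_0\backslash H$ by writing $h=\n(B)\m(a)k$ with $B\in\Sym/\cH$. The measure is $\delta(a)^{-1}dB\,da\,dk$, where $\delta(a)=\prod_\alpha|\det a_\alpha|^{n_\alpha+1}$.

\subsection{The local integrals}
For $f\in\cS(X)$, $\phi\in\cS(\bV)$ and $y\in Y^\circ$, define
\begin{equation}\label{eq:I}
   I(f,\phi)(y)=\int_{N_0\backslash H}f(x_0h)\,\omega(h)\phi(y)\,dh .
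\end{equation}
The integrand is left $N_0$-invariant by \eqref{eq:weil}, because $T(y)\in\cH^\perp$.

\begin{prop}\label{prop:conv}
\begin{enumerate}[leftmargin=2em,label=(\roman*)]
\item For $f\in\cS(X)$, we have
\[
   \int_{\Sym/\cH}|f(x_0\n(B)\m(a)k)|\,dB\ll_A\hgt{a}^c\,(1+\|a^{-1}\|)^{-A}.
\]
If $v$ is finite, the left hand side vanishes when $\|a^{-1}\|$ is large. For almost all $v$ and $f=b_{X,v}$, it vanishes unless $a^{-1}$ is integral, and it is at most $\hgt{a}^c$ with $c$ independent of $v$.
\item The integral \eqref{eq:I} converges absolutely and defines a smooth function on $Y^\circ$.
\item For almost all $v$, the function $b_{Y,v}=I(b_{X,v},\mathbf{1}_{\bV(\cO_v)})$ is supported on $Y(\cO_v)$ and equals $1$ on $Y^\circ(\cO_v)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $x=x_0\n(B)\m(a)k$. Then $a^{-1}=p(xk^{-1})$ and $B=p'(xk^{-1}\m(a)^{-1})$. Hence
\begin{equation}\label{eq:coords}
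   \|a\|^{-1}\ll\|a^{-1}\|\ll\|x\|,\qquad \|B\|\ll\hgt{a}^c\|x\| .
\end{equation}
For any fixed $l$, (X1) now gives
\[
   |f(x)|\ll_A\|a\|^c\,(1+\|a^{-1}\|)^{-A}\,\big(1+\hgt{a}^{-c}\|B\|\big)^{-l}.
\]
Take $l$ large and integrate over $B$. The statements on supports also follow from \eqref{eq:coords}. For almost all $v$, the implied constants in \eqref{eq:coords} are $1$ and the exponent is independent of $v$, so the last assertion follows from (X3).

(ii) For $y\in Y^\circ$ the vectors $y_0,\dots,y_d$ are linearly independent, so $\|ya\|\gg\|a\|$ locally uniformly in $y$. Therefore
\[
   |\omega(\n(B)\m(a)k)\phi(y)|\ll_A\hgt{a}^c(1+\|a\|)^{-A}.
\]
Together with (i), this bounds the integral over $B$ by every negative power of $\hgt{a}$, which proves convergence. If $v$ is finite, only a compact set of $(B,a)$ contributes, locally uniformly in $y$. If $v$ is infinite, derivatives in $y$ contribute polynomials in $B$ and $a$, which are absorbed by the same estimates.

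(iii) If the integrand is nonzero at $\n(B)\m(a)k$, then $a^{-1}$ and $ya$ are integral, so $y$ is integral. If moreover $\det T(y)$ is a unit, the integrality of $ya$ forces that of $a$. Then $a\in M(\cO_v)$, and $B$ is integral modulo $\cH$ by \eqref{eq:coords}. So the integrand is the characteristic function of $N_0\backslash N_0K$.
\end{proof}

We define $\cS(Y)$ to be the linear span of the functions $I(f,\phi)$.

\subsection{Sections supported on the open orbit}
For $f\in\cS(X)$ and $T\in\cH^\perp$, put
\begin{equation}\label{eq:fT}
   f^T(h)=\int_{\Sym/\cH}f(x_0\n(B)h)\,\psi_T(B)\,dB .
\end{equation}
We call $f$ \emph{regular} if $f\in C_c^\infty(x_0H)$ and $f^T=0$ for all $T\in\cH^\perp$ with $\det T=0$.

\begin{prop}\label{prop:regular}
$\cS(Y)$ contains $\phi|_{Y^\circ}$ for every $\phi\in\cS(\bV)$, and in particular it contains $C_c^\infty(Y^\circ)$. If $v$ is finite, every $u\in C_c^\infty(Y^\circ)$ equals $I(f,\phi)$ for some $\phi\in\cS(\bV)$ and some regular $f$.
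\end{prop}

\begin{proof}
For $\eta\in C_c^\infty(H)$, define $f_\eta\in C_c^\infty(x_0H)\subset\cS(X)$ by $f_\eta(x_0h)=\int_{\cH}\eta(\n(B)h)\,dB$. Then $I(f_\eta,\phi)=\omega(\eta)\phi|_{Y^\circ}$. The functions $\omega(\eta)\phi$ span $\cS(\bV)$. This is clear for finite $v$, and is the Dixmier--Malliavin theorem \cite{DM} for infinite $v$. Since $Y^\circ$ is closed in the open set $\{\det T(y)\neq0\}$ of $\bV$, every $u\in C_c^\infty(Y^\circ)$ extends to a smooth $\phi$ with compact support in that open set. This proves the first assertion.

Let $v$ be finite and take such an extension $\phi$ of $u$. Let $\varepsilon$ be the idempotent of a compact open subgroup of $H$ fixing $\phi$. Choose $\kappa\in C_c^\infty(\Sym)$ such that $\hat\kappa(T)=\int\kappa(B)\psi_T(B)\,dB$ equals $1$ on $T(\mathrm{supp}\,\phi)$ and vanishes on singular matrices. Put
\[
   \eta(h)=\int_{\Sym}\kappa(B)\,\varepsilon(\n(-B)h)\,dB .
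\]
Then $\omega(\eta)\phi(y)=\hat\kappa(T(y))\phi(y)=\phi(y)$, so $I(f_\eta,\phi)=u$. Also
\[
   f_\eta^T(h)=\hat\kappa(T)\int_{\Sym}\varepsilon(\n(B)h)\,\psi_T(B)\,dB,
\]
so $f_\eta$ is regular.
\end{proof}

\subsection{The inner product formula}
In the variable $T$, give $\Sym$ and $\cH^\perp$ the measures dual, under $\psi_T(B)$, to our measures on $\Sym$ and $\Sym/\cH$. For invertible $T$, let $\mu_T$ be the measure on the fiber $\{y:T(y)=T\}$ obtained by dividing $dy$ by $dT$. The Leray measure on $Y^\circ$ is $\mu=\int_{\cH^\perp}\mu_T\,dT$. It has full support.

Let $\Xi$ be Harish-Chandra's function on $H$. Put $\Psi(h)=\Xi(h)(1+\log\|h\|)^{-l}$, where $\|h\|\geq1$ is the operator norm and $l$ is large. We use the following standard facts \cite[\S1.5]{BP}:
\begin{enumerate}
\item[--] $\Psi$ is bi-$K$-invariant, and $\Psi(hg)\asymp\Psi(h)$ for $g$ in a compact set,
\item[--] $\int_H\Psi\,\Xi<\infty$ and $\int_N\Psi<\infty$,
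\item[--] $\Xi\gg\delta_0^{-1/2}$ on the positive Weyl chamber, where $\delta_0$ is the modulus character of a Borel subgroup.
\end{enumerate}

\begin{prop}\label{prop:inner}
The functions $I(f,\phi)$ belong to $L^2(Y^\circ,\mu)$, and
\begin{equation}\label{eq:inner}
   \big\langle I(f,\phi),I(f',\phi')\big\rangle_{Y}=\int_H\langle R(h)f,f'\rangle_X\,\langle\omega(h)\phi,\phi'\rangle_{\bV}\,dh .
\end{equation}
The right hand side converges absolutely.
\end{prop}

\begin{proof}
Put $\Phi(h)=\langle\omega(h)\phi,\phi'\rangle_\bV$.

\vspace{.5em}
\noindent\underline{Bounding the right hand side.} Write $h=k\m(a)k'$, where $a$ is diagonal and its entries in each block satisfy $|a_{\alpha,1}|\geq\dots\geq|a_{\alpha,n_\alpha}|\geq1$. By \eqref{eq:weil},
\[
   |\Phi(h)|\leq\prod_\alpha|\det a_\alpha|^{-\frac{\dim V_\alpha}{2}}\cdot\|\omega(k')\phi\|_{L^1}\,\|\omega(k^{-1})\phi'\|_{L^\infty}.
\]
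Since $\delta_0^{1/2}(\m(a))=\prod_{\alpha,j}|a_{\alpha,j}|^{n_\alpha+1-j}$, the assumption \eqref{eq:dim} gives
\[
   |\Phi(h)|\ll\delta_0^{-1/2}(\m(a))\,|\det a|^{-1}\ll\Psi(h).
\]

The group $N_0$ is amenable, so $L^2(N_0\backslash H)$ is weakly contained in $L^2(H)$. By \cite{CHH}, the matrix coefficients of its $K$-fixed unit vectors are bounded by $\Xi$. As $\Psi$ is bi-$K$-invariant, the integral $\int_H\langle R(h)|f|,|f'|\rangle\Psi(h)\,dh$ is unchanged if we average $|f|$ and $|f'|$ over $K$. Hence, for all $f,f'\in L^2(X)$,
\begin{equation}\label{eq:bdd}
   \int_H\big|\langle R(h)f,f'\rangle_X\,\Phi(h)\big|\,dh\ \ll_{\phi,\phi'}\ \|f\|_{L^2}\|f'\|_{L^2}\int_H\Psi\,\Xi .
\end{equation}

\noindent\underline{Integrating over $N_0$.} We claim that
\begin{equation}\label{eq:N0}
   \int_{\cH}\Phi(\n(B))\,dB=\int_{Y^\circ}\phi\,\overline{\phi'}\,d\mu .
\end{equation}
By \eqref{eq:weil}, the function $B\mapsto\Phi(\n(B))$ on $\Sym$ is the Fourier transform of the pushforward of $\phi\overline{\phi'}\,dy$ under $T$. It is integrable, so this pushforward has a bounded continuous density $\rho$. The function $\rho$ has compact support if $v$ is finite. If $v$ is infinite it decreases rapidly, as one sees on multiplying $\phi$ by polynomials in $T(y)$.

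For invertible $T$ we have $\rho(T)=\int\phi\overline{\phi'}\,d\mu_T$. Indeed, this holds almost everywhere, and the right hand side is continuous at $T$, because the nearby fibers are translates of the fiber over $T$ by elements $a\in M$ close to $1$.

By the first two properties of $\Psi$, it is integrable over $N_0$, and the function
\[
   B\longmapsto\int_\cH\Phi(\n(B+B'))\,dB'
\]
is continuous and integrable on $\Sym/\cH$. Its inverse Fourier transform is the integrable function $\rho|_{\cH^\perp}$. So its value at $0$ is $\int_{\cH^\perp}\rho(T)\,dT$. The singular matrices have measure zero in $\cH^\perp$, and \eqref{eq:N0} follows. (The case $\phi'=\phi$ shows that the right hand side of \eqref{eq:N0} always converges absolutely.)

\vspace{.5em}
\noindent\underline{Conclusion.} First let $f,f'$ be continuous and compactly supported on $N_0\backslash H$. Apply \eqref{eq:N0} to $\omega(h)\phi$ and $\omega(h')\phi'$. The left hand side of \eqref{eq:inner} becomes
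\begin{align*}
   &\iint_{(N_0\backslash H)^2}f(x_0h)\,\overline{f'(x_0h')}\int_\cH\Phi\big(h'^{-1}\n(B)h\big)\,dB\,dh\,dh'\\
   =&\int_{N_0\backslash H}\int_Hf(x_0h'g)\,\overline{f'(x_0h')}\,\Phi(g)\,dg\,dh',
\end{align*}
which is the right hand side.

For $f\in\cS(X)$, let $f_i$ be the products of $f$ with a sequence of compactly supported cutoffs on $N_0\backslash H$ increasing to $1$. Then $f_i\to f$ in $L^2(X)$, and $I(f_i,\phi)\to I(f,\phi)$ pointwise by Proposition~\ref{prop:conv}. By the case just treated and \eqref{eq:bdd}, the sequence $I(f_i,\phi)$ is Cauchy in $L^2(Y^\circ)$. So it converges to $I(f,\phi)$ in $L^2(Y^\circ)$. Doing the same for $f'$, we can pass to the limit in \eqref{eq:inner}.
\end{proof}

\subsection{The Fourier transform}

\begin{prop}\label{prop:FT}
There is a unique linear automorphism $\cF_Y$ of $\cS(Y)$ such that
\[
   \cF_YI(f,\phi)=I(\cF_Xf,\phi).
\]
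It has all the properties in {\rm(i)} of Theorem~\ref{thm:intro}, and it fixes $b_{Y,v}$ for almost all $v$.
\end{prop}

\begin{proof}
By (X2), $\langle R(h)\cF_Xf,\cF_Xf'\rangle_X=\langle R(h)f,f'\rangle_X$. So \eqref{eq:inner} shows that, for all finite sums,
\[
   \Big\|\sum_iI(\cF_Xf_i,\phi_i)\Big\|_{L^2}=\Big\|\sum_iI(f_i,\phi_i)\Big\|_{L^2}.
\]
A continuous function on $Y^\circ$ of norm zero vanishes. Hence $\cF_Y$ is well defined and isometric. It is surjective because $\cF_X$ is. By Proposition~\ref{prop:regular}, $\cS(Y)$ is dense in $L^2(Y^\circ)$, so $\cF_Y$ extends to a unitary operator. It fixes $b_{Y,v}$ by (X3).

It remains to check equivariance. The group $\prod_\alpha\mathrm{O}(V_\alpha)$ acts on $I(f,\phi)$ through $\phi$ alone, so it preserves $\cS(Y)$ and commutes with $\cF_Y$. Put $\chi_\bV=\prod_\alpha\chi_{V_\alpha}^{n_\alpha}$. Using \eqref{eq:weil}, (ii) of Proposition~\ref{prop:orbit} and the substitution $h\mapsto\m(\lambda)^{-1}h$, we get
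\[
   \sigma(\lambda)I(f,\phi)=\chi_\bV(\lambda)\,I(\sigma_X(\lambda)f,\phi).
\]
Since $\chi_\bV^2=1$, (X2) gives $\cF_Y\sigma(\lambda)=\sigma(\lambda^{-1})\cF_Y$.

Similarly, \eqref{eq:repar} gives $I(f,\phi)(ya_g)=I(R(j_g)f,\phi)(y)$. So we need to know that $R(j_g)$ preserves $\cS(X)$ and commutes with $\cF_X$. In case (A) this holds because $j_g\in G$. In case (B), $j_g$ acts on $\bW_+$ by some $\gamma\in\GL(\bW_+)$, and on $U$ by $\bigwedge^n\gamma$ divided by a square root of $\det\gamma$. This map normalizes $G$, and preserves $\cS(X)$ by transport of structure. It preserves the wedge pairing $\langle\,,\,\rangle_U$, and by \eqref{eq:repar} it preserves the measure on $X$. Hence it commutes with $\cF_X$, by the description of $\cF_X$ in (X2).
\end{proof}

\section{The summation formula}
Now let $K=\prod_vK_v$. Let $f\in\cS(X(\bA))$ and $\phi\in\cS(\bV(\bA))$ be pure tensors. We define $I(f,\phi)$ and $f^T$ by the adelic versions of \eqref{eq:I} and \eqref{eq:fT}. They are the products of their local counterparts.

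\subsection{Two estimates}
We call a function $\Omega$ on $M(\bA)\times K$ \emph{small} if there is a $c$ such that
\[
   |\Omega(a,k)|\ll_A\hgt{a}^c\,|\det a|^{-A}\qquad\text{for all }A\geq0 .
\]

\begin{prop}\label{prop:est}
\begin{enumerate}[leftmargin=2em,label=(\roman*)]
\item Given $f$ and $c$, for all sufficiently large $A$ we have
\[
   \int_{M(\bA)\times K}\int_{(\Sym/\cH)(\bA)}|f(x_0\n(B)\m(a)k)|\ \hgt{a}^c|\det a|^{-A}\ \delta(a)^{-1}\,dB\,da\,dk<\infty .
\]
\item Let $Z$ be an algebraic representation of $M$ over $F$, and let $\Delta$ be a polynomial on $Z$ with $\Delta(z\cdot a)=(\det a)^2\Delta(z)$. Let $\xi\geq0$ be a function on $Z(\bA)$ which vanishes unless $z_f$ lies in a fixed compact set, and which satisfies $\xi(z)\ll_A(1+\|z_\infty\|)^{-A}$. Then the function
\[
   \sum_{z\in Z(F),\ \Delta(z)\neq0}\xi(z\cdot a)
\]
is small.
\end{enumerate}
\end{prop}

\begin{proof}
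(i) Put $b=a^{-1}$. By Cramer's rule, $\hgt{b}_v\ll\max\{1,\|b\|_v\}^{n+1}|\det b|_v^{-1}$, with implied constant $1$ at the finite places. Combine this with the product over all $v$ of the bounds in (i) of Proposition~\ref{prop:conv}. We see that, for every $l$, the integral is at most a constant times
\[
   \int_{M(\bA)}\mathbf{1}_C(b_f)\,(1+\|b_\infty\|)^{-l}\,|\det b|^{A-c'}\,db .
\]
Here $C$ is a compact set of finite adelic matrices, and $c'$ is independent of $A$ and $l$. This is dominated by a product of Godement--Jacquet integrals for the trivial representations of the groups $\GL(n_\alpha)$. It converges if $A-c'>n$ and $l$ is large in terms of $A$.

(ii) Let $z\in Z(F)$ with $\Delta(z)\neq0$ and $\xi(z\cdot a)\neq0$. By the product formula, $|\Delta(z\cdot a)|=|\det a|^2$. The finite places contribute a bounded factor to the left hand side. Hence
\[
   1+\|(z\cdot a)_\infty\|\gg|\det a|^{\epsilon}
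\]
for a fixed $\epsilon>0$, and so, for any fixed $l$,
\[
   \xi(z\cdot a)\ll_A|\det a|^{-A}\,(1+\|(z\cdot a)_\infty\|)^{-l}.
\]
The vectors $z$ which contribute lie in $q^{-1}\Lambda$, where $\Lambda$ is a fixed lattice and $q\ll\hgt{a}^c$ is a positive integer. They also satisfy $1+\|z_\infty\|\ll\hgt{a}^c(1+\|(z\cdot a)_\infty\|)$. So for one large $l$, the sum of $(1+\|(z\cdot a)_\infty\|)^{-l}$ over them is bounded by a fixed power of $\hgt{a}$.
\end{proof}

\subsection{The global integrals}
Let $\theta$ be a function on $[H]$ of uniform moderate growth. This means that $\theta$ is smooth, is right invariant under a compact open subgroup of $H(\bA_f)$, and satisfies $|R(D)\theta(h)|\leq C_D\hgt{h}^c$ for all $D$ in the archimedean enveloping algebra, with $c$ independent of $D$. For $T\in\Sym(F)$, put
\[
   \theta_T(h)=\int_{[\Sym]}\theta(\n(B)h)\,\psi_T(-B)\,dB,
\]
and define
\begin{equation}\label{eq:Z}
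   Z(f,\theta)=\sum_{\substack{T\in\cH^\perp(F)\\ \det T\neq0}}\ \int_{N(\bA)\backslash H(\bA)}f^T(h)\,\theta_T(h)\,dh .
\end{equation}
We also put
\[
   \Theta_f(h)=\sum_{x\in X(F)}f(xh),\qquad \theta_\phi(h)=\sum_{y\in\bV(F)}\omega(h)\phi(y).
\]
The first series converges absolutely and locally uniformly, by (X1), (X3) and the product formula. The second is the usual theta function on $[H]$, which has uniform moderate growth.

\begin{prop}\label{prop:Z}
\begin{enumerate}[leftmargin=2em,label=(\roman*)]
\item The expression \eqref{eq:Z} converges absolutely. Given $\theta$, there is a sequence $\theta_i\in C_c^\infty([H])$ such that $Z(f,\theta_i)\to Z(f,\theta)$ for every $f$.
\item If $f_w$ is regular for some finite place $w$, and $\theta\in C_c^\infty([H])$, then
\[
   Z(f,\theta)=\int_{[H]}\Theta_f(h)\,\theta(h)\,dh .
\]
\item For all $f$ and $\phi$,
\[
   Z(f,\theta_\phi)=\sum_{y\in Y^\circ(F)}I(f,\phi)(y).
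\]
Moreover, $\sum_{y\in Y^\circ(F)}|I(f,\phi)(\lambda y)|\ll_A|\lambda|^{-A}$ for $\lambda\in\bA^\times$ with $|\lambda|\geq1$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) For all $B\in\Sym(\bA)$, we have
\[
   \theta_T\big(\m(a)k\cdot k^{-1}\n(B)k\big)=\psi_{\tp{a}Ta}(B)\,\theta_T(\m(a)k).
\]
Taking $B$ in a small compact open subgroup of $\Sym(\bA_f)$, we see that $\theta_T(\m(a)k)$ vanishes unless $(\tp{a}Ta)_f$ lies in a fixed compact set. Differentiating in $B_\infty$, we get
\[
   |\theta_T(\m(a)k)|\ll_A\hgt{a}^c\,\big(1+\|(\tp{a}Ta)_\infty\|\big)^{-A}.
\]
Thus $|\theta_T(\m(a)k)|\leq\hgt{a}^c\,\xi(\tp{a}Ta)$, with $\xi$ as in (ii) of Proposition~\ref{prop:est} for $Z=\Sym$ and $\Delta=\det$. The majorant depends only on the level, the growth exponent and the constants $C_D$ of $\theta$. Its sum over invertible $T$ is small, so \eqref{eq:Z} converges absolutely by (i) of Proposition~\ref{prop:est}.

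Exhaust $[H]$ by compact sets. Convolve their characteristic functions on the right with a fixed function in $C_c^\infty(H(\bA))$ of integral $1$, and multiply the results by $\theta$. We obtain functions $\theta_i\in C_c^\infty([H])$ converging locally uniformly to $\theta$. They have a common level, a common growth exponent and common constants $C_D$. So they have a common majorant, and dominated convergence applies.

(ii) Since $f_w$ is supported on the open orbit, $\Theta_f(h)=\sum_{\gamma\in N_0(F)\backslash H(F)}f(x_0\gamma h)$. As $\theta$ has compact support, we can unfold:
\begin{align*}
   \int_{[H]}\Theta_f(h)\,\theta(h)\,dh
   &=\int_{N_0(\bA)\backslash H(\bA)}f(x_0h)\int_{[\cH]}\theta(\n(B)h)\,dB\,dh\\
   &=\int_{N_0(\bA)\backslash H(\bA)}f(x_0h)\sum_{T\in\cH^\perp(F)}\theta_T(h)\,dh\\
   &=\int_{N(\bA)\backslash H(\bA)}\ \sum_{T\in\cH^\perp(F)}f^T(h)\,\theta_T(h)\,dh .
\end{align*}
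In the last step we integrated over $N_0(\bA)\backslash N(\bA)$ for fixed $h$. This is allowed because $f(x_0\n(B)h)$ is integrable in $B$ and the Fourier series of $\theta$ converges absolutely. If $\det T=0$, then $f^T$ has the factor $f_w^T=0$. The remaining terms give \eqref{eq:Z}.

(iii) By \eqref{eq:weil}, $(\theta_\phi)_T(h)=\sum_{T(y)=T}\omega(h)\phi(y)$. Apply (ii) of Proposition~\ref{prop:est} with $Z=\bV$, $\Delta(y)=\det T(y)$ and $\xi=\sup_{k\in K}|\omega(k)\phi|$. It shows that $\sum_{y\in Y^\circ(F)}|\omega(\m(a)k)\phi(y)|$ is small. By (i) of the same proposition we may interchange the sums and integrals, and
\[
   Z(f,\theta_\phi)=\sum_{y\in Y^\circ(F)}\int_{N(\bA)\backslash H(\bA)}f^{T(y)}(h)\,\omega(h)\phi(y)\,dh=\sum_{y\in Y^\circ(F)}I(f,\phi)(y).
\]
For the last assertion, multiply $\lambda$ by an element of $F^\times$ so that $\hgt{\lambda}\ll|\lambda|$. The same estimate, applied to $\lambda a$, gives
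\[
   \sum_{y\in Y^\circ(F)}|\omega(\m(a)k)\phi(\lambda y)|\ll_A|\lambda|^{c-nA}\,\hgt{a}^c\,|\det a|^{-A}.
\]
Now integrate against $|f|$, with $A$ large.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
The local assertions are Propositions~\ref{prop:conv}, \ref{prop:regular}, \ref{prop:inner} and~\ref{prop:FT}.

Let $u$ be as in (ii). By Proposition~\ref{prop:regular}, we can write
\[
   u_{v_1}=I(f_{v_1},\phi_{v_1}),\qquad \cF_Yu_{v_2}=I(f'_{v_2},\phi_{v_2})
\]
with $f_{v_1}$ and $f'_{v_2}$ regular. Put $f_{v_2}=\cF_X^{-1}f'_{v_2}$, so that $u_{v_2}=I(f_{v_2},\phi_{v_2})$. By linearity at the other places, we may assume that $u=I(f,\phi)$ for pure tensors $f,\phi$ with these components. Then $\cF_Yu=I(\cF_Xf,\phi)$, the function $f$ is regular at $v_1$, and $\cF_Xf$ is regular at $v_2$.

Applying (X4) to the translates $R(h)f$ gives $\Theta_f=\Theta_{\cF_Xf}$ on $[H]$. By (ii) of Proposition~\ref{prop:Z},
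\[
   Z(f,\theta)=Z(\cF_Xf,\theta)
\]
for all $\theta\in C_c^\infty([H])$. By (i) of that proposition, the same identity holds for every $\theta$ of uniform moderate growth. Taking $\theta=\theta_\phi$ and using (iii) of that proposition proves (ii) of the theorem.

For $\lambda\in\bA^\times$, the function $\sigma(\lambda)u$ also satisfies the assumptions in (ii). Hence
\[
   \sum_{y\in Y^\circ(F)}\sigma(\lambda)u(y)=\sum_{y\in Y^\circ(F)}\sigma(\lambda^{-1})\cF_Yu(y).
\]
By (iii) of Proposition~\ref{prop:Z}, the left hand side decreases rapidly as $|\lambda|\to\infty$, and the right hand side decreases rapidly as $|\lambda|\to0$. Integrating against $\chi(\lambda)$ and substituting $\lambda\mapsto\lambda^{-1}$ on the right proves (iii).
\end{proof}

Finally, we verify the assertion on sphericity made in the introduction.

\begin{prop}\label{prop:spherical}
In case {\rm(B)} with $d=2$, $Y$ is an affine spherical variety for the group $\SO(V_0)\times\SO(V_1)\times\GL(1)^2$, where the torus acts by changes of parameter and by scalars.
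\end{prop}

\begin{proof}
We work over $\bar F$. Let $C\subset V_0$ be the isotropic cone. Then $Y$ is a hypersurface in $C\times V_1\times C$, so it is a complete intersection. It is smooth where $y_0,y_1,y_2$ are all nonzero, and the complement of this locus has codimension at least $2$. Hence $Y$ is normal. Being a cone, it is connected, and therefore irreducible.

Send $y\in Y^\circ$ to the three lines spanned by $y_0,y_1,y_2$. The image is the product of the variety of pairs of non-orthogonal isotropic lines in $V_0$ with the variety of anisotropic lines in $V_1$. These are symmetric spaces for $\SO(V_0)$ and $\SO(V_1)$, so each has an open orbit under a Borel subgroup. Every fiber is a torsor under $\{(s_0,s_1,s_2):s_0s_2=s_1^2\}$, and so is a single orbit of $\GL(1)^2$. Hence a Borel subgroup has an open orbit on $Y$.
\end{proof}

\end{document}
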